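\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Rigid interfaces on periodic graphs and amenable groups]{Rigid interfaces for the Ising model on periodic graphs and amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the existence of non-periodic Gibbs states for the ferromagnetic Ising model on graphs with a cocompact group of symmetries. On every periodic graph of dimension at least three, with arbitrary positive periodic couplings, we prove that at low temperature there are Gibbs states with a rigid interface, and hence infinitely many extremal states. No reflection symmetry is assumed, and the ground-state interfaces may be infinitely degenerate. The result holds, more generally, whenever the group of symmetries is amenable and virtually surjects onto $\Z^3$. The direction of the interface is found by applying the Borsuk--Ulam theorem on the boundary of the Wulff polytope. Its rigidity follows from a Peierls estimate obtained by sorting translated copies of the system. As a further application, we construct such states on every nilpotent group of at least cubic growth, provided that next-nearest neighbors interact.
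\end{abstract}
\maketitle

\section{Introduction}
A classical theorem of Dobrushin \cite{Dob} says that, at low temperature, the Ising model on $\Z^d$, $d\geq3$, has Gibbs states in which the two pure phases are separated by an interface that stays close to a coordinate hyperplane. By translation one gets infinitely many extremal states. The proof uses the fact that a coordinate hyperplane is an isolated ground-state interface: every deformation costs an energy proportional to the size of its walls, and a wall can be removed by shifting the part of the interface that it encloses. On $\Z^2$, in contrast, the plus and minus states are the only extremal ones \cite{Aiz,Hig}. We refer to \cite{FV,Geo} for an account of these results.

On more general graphs the invariant Gibbs states are well understood. They are mixtures of the plus and minus states for finite-range translation-invariant ferromagnets on $\Z^d$, by a theorem of Bodineau \cite{Bod}, and on all amenable transitive graphs, by a theorem of Raoufi \cite{Rao}. Much less is known about whether a given graph carries any other state at low temperature. We call this the \emph{interface problem}.

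We consider the problem in the following setting. Let $G=(V,E)$ be an infinite, connected and locally finite graph. Each edge appears in $E$ with both orientations, and we write $e^-$, $e^+$ and $\bar e$ for the tail, the head and the reverse of $e\in E$. Let $J\colon E\to(0,\infty)$ satisfy $J(\bar e)=J(e)$. We say that $(G,J)$ is a \emph{$\Gamma$-network} if the group $\Gamma$ acts on $G$ by automorphisms that preserve $J$, and the action on $V$ is free and has finitely many orbits. The $\Z^d$-networks are the periodic graphs, or crystal lattices, of dimension $d$ with periodic couplings. Cayley graphs are another class of examples. A Gibbs state of the zero-field Ising model with couplings $J$ is \emph{periodic} if it is invariant under a finite-index subgroup of $\Gamma$.

The available constructions of interface states in Euclidean lattices are of two kinds. The first kind extends Dobrushin's expansion, see \cite{BLPO} and the general theory of Holick\'y, Koteck\'y and Zahradn\'ik \cite{HKZ}, and requires a Peierls condition for the ground-state interface. The second kind uses reflections. It includes the correlation inequality of van Beijeren \cite{vB}, the reflection positivity method of Shlosman and Vignaud \cite{SV}, and the recent proof by Jiang and Lang \cite{JL} that the nearest-neighbor model on $\Z^d$, $d\geq4$, has interface states at all subcritical temperatures. For general periodic couplings there is a theory at zero temperature: Caffarelli and de la Llave \cite{CL} constructed plane-like ground states in all directions, and Chambolle and Kreutz \cite{CK} proved that the Wulff shape is a polytope. Interface states are also known on hyperbolic lattices and on some other non-amenable graphs \cite{SS,DCL}. To our knowledge, the interface problem has remained open for general periodic graphs, already in dimension three.

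A first difficulty is that a network need not have any reflection, and its ground-state interfaces may be infinitely degenerate in all directions. For instance, once every edge is subdivided into two equal bonds, a broken bond can be moved to the other half of its edge at no cost. A second difficulty is the choice of the direction, which matters even in $\Z^3$, where tilted interfaces on the torus are rough at low temperature \cite{LL}. Our main result requires no hypothesis on the ground states and no symmetry besides $\Gamma$.

\begin{thm}\label{th:main}
Let $\Gamma$ be an amenable group with a finite-index subgroup that surjects onto $\Z^3$, and let $(G,J)$ be a $\Gamma$-network. Then, for every sufficiently large inverse temperature $\beta$, the Ising model on $(G,J)$ has infinitely many extremal Gibbs states that are not periodic. In particular, this holds on every periodic graph of dimension at least three, for all positive periodic couplings.
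\end{thm}

To describe these states we need two definitions. For a function $u$ on $V$ we set $du(e)\coloneqq u(e^+)-u(e^-)$.

\begin{defn}
A function $\psi\colon V\to\R$ is a \emph{height function} if there is a surjective homomorphism $\varphi\colon\Gamma\to\Z$ such that $\psi(gv)=\psi(v)+\varphi(g)$ for all $g\in\Gamma$ and $v\in V$. The \emph{sheets} of $\psi$ are the connected components of the subgraphs induced by its level sets.
\end{defn}

\begin{defn}
A \emph{flow} is a $\Gamma$-invariant function $f\colon E\to\R$ such that $f(\bar e)=-f(e)$ for all $e\in E$ and $\dive f(v)\coloneqq\sum_{e^-=v}f(e)=0$ for all $v\in V$. A height function $\psi$ is \emph{calibrated} if there is a flow $f$ with $|f|\leq J$ such that
\[
f(e)=J(e)\quad\text{if and only if}\quad d\psi(e)>0.
\]
\end{defn}

\noindent One large sheet of a calibrated height function is enough to make the interface rigid, whatever the other sheets look like. By a \emph{cluster} of a sheet we mean a maximal connected subset of the sheet on which the spin is constant.

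\begin{thm}\label{th:rigid}
Let $\Gamma$ be amenable, let $(G,J)$ be a $\Gamma$-network, and let $\psi$ be a calibrated height function with homomorphism $\varphi$. Assume that $\psi$ has a sheet $C_0$ of superlinear volume growth. Set $s(g)\coloneqq1$ if $\varphi(g)>0$ and $s(g)\coloneqq-1$ otherwise. Then there are $c_0,\beta_0>0$ such that, for every $\beta\geq\beta_0$, there is a $(\ker\varphi)$-invariant Gibbs state $\mu$ with the following properties for every $g\in\Gamma$.
\begin{itemize}
\item[(i)] For every $v\in gC_0$ one has $\mu(\sigma_v\neq s(g))\leq e^{-c_0\beta}$.
\item[(ii)] Almost surely, $gC_0$ has an infinite cluster of sign $s(g)$ and none of sign $-s(g)$.
\end{itemize}
\end{thm}

The usual Peierls argument does not apply inside a sheet, because the rest of the graph acts on it in a way that is not invariant under spin flip. We consider instead many copies of the system, each containing a translate of a given contour, and we sort their spins at every vertex. Broken edges with opposite orientations cancel, and the $2k$ functions theorem of Rinott--Saks \cite{RS} and Aharoni--Keich \cite{AK} turns the gain in energy into a bound on the probability of the contour. The edges that find no partner are paired with additional copies that contain a periodic interface. The resulting inequality plays the role of a chessboard estimate \cite{FILS}, without reflection positivity. Maxima and minima of translated ground states were used in \cite{CL}, and Ruozzi \cite{Ruo} applied the $2k$ functions theorem to copies of a log-supermodular model in order to bound partition functions of graph covers.

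The other ingredient of Theorem~\ref{th:main} is a statement about flows.

\begin{thm}\label{th:direction}
If $\Gamma$ surjects onto $\Z^3$, then every $\Gamma$-network has a calibrated height function with a sheet of at least quadratic volume growth.
\end{thm}

By \cite{Aiz,Hig}, one cannot replace $\Z^3$ with $\Z^2$ in Theorem~\ref{th:main}. Theorem~\ref{th:rigid} does cover further graphs, such as all nilpotent Cayley graphs of at least cubic growth with next-nearest-neighbor interactions (Corollary~\ref{cor:nilpotent}). However, it does not solve the interface problem on all amenable groups; see Remark~\ref{rmk:limits}.

The paper is organized as follows. Section~\ref{sec:prelim} fixes the notation and recalls the results that we use. In Section~\ref{sec:slabs} we confine an interface to a slab and estimate its free energy, uniformly in the width of the slab. Section~\ref{sec:proof} contains the sorting argument and the proof of Theorem~\ref{th:rigid}. Theorems~\ref{th:direction} and~\ref{th:main} are proved in Section~\ref{sec:heights}, and Section~\ref{sec:cayley} deals with Cayley graphs.

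\section{Preliminaries}\label{sec:prelim}
Let $(G,J)$ be a $\Gamma$-network. We denote by $q$ the number of $\Gamma$-orbits in $V$ and by $\Delta$ the maximal degree. For $A\subseteq V$ we set $\partial A\coloneqq\{e\in E:e^-\in A,\ e^+\notin A\}$, and we write $\partial_C$ for the boundary taken in a subgraph $C$. If $a$ is a function on a finite set $Y$, then $a(Y)$ is the sum of its values. If $a$ and $Y$ are invariant under a group $N$, then $a(Y/N)$ is the sum over a set of representatives of the orbits. For $Y\subseteq E$ we consider the event
\[
[Y]\coloneqq\{\sigma\in\{-1,1\}^V:\sigma_{e^-}=1\text{ and }\sigma_{e^+}=-1\text{ for all }e\in Y\}.
\]
The Ising model at inverse temperature $\beta$ and with field $b\colon V\to\R$ has formal weight
\begin{equation}\label{eq:weight}
\exp\Big(-2\beta\sum_{e}J(e)\one_{[\{e\}]}(\sigma)+\sum_v b(v)\sigma_v\Big).
\end{equation}
When no field is mentioned, it is zero. We use the FKG and Griffiths inequalities and the following standard facts, see \cite{FV,Geo}. The finite-volume measures with plus boundary condition converge to a \emph{maximal} Gibbs state. This state is tail trivial, has all the symmetries of the model, and is stochastically increasing in the field, also when some spins are frozen by fields equal to $\pm\infty$. Every Gibbs state is a mixture of extremal ones.

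Let $f$ be a $\Gamma$-invariant antisymmetric function on $E$, let $N$ be a subgroup of $\Gamma$, and let $u\colon V\to\R$ be $N$-invariant and supported on finitely many $N$-orbits. Replacing $e$ by $\bar e$ in the terms that contain $u(e^+)$, one finds
\begin{equation}\label{eq:parts}
\sum_{e\in E/N}f(e)\,du(e)=-2\sum_{v\in V/N}u(v)\dive f(v).
\end{equation}

\begin{rmk}\label{rmk:folner}
Let a countable amenable group $N$ act on a locally finite graph, freely on the vertices and with a finite set $V_0$ of orbit representatives. Let $F$ run along a F\o lner sequence of finite subsets of $N$, so that $|Fg\,\triangle\,F|=o(|F|)$ for each $g\in N$. Then $FV_0$ meets every orbit in exactly $|F|$ points. For each vertex $v$, all but $o(|F|)$ elements $g\in F$ satisfy $gv\in FV_0$. In particular, $FV_0$ has $o(|F|)$ boundary edges. Throughout the paper, all other parameters are kept fixed in the symbol $o(|F|)$.
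\end{rmk}

\begin{defn}
A finite set of vertices of an infinite, connected and locally finite graph is \emph{full} if all the components of its complement are infinite. The \emph{filling} of a finite set $R$ is the union of $R$ and of the finite components of its complement. For a finite set $B$, we denote by $\cD(B)$ the family of the full sets all of whose components meet $B$, including the empty set.
\end{defn}

\noindent The filling $D$ of $R$ is full and satisfies $\partial D\subseteq\partial R$. If every component of $R$ meets $B$, then $D\in\cD(B)$.

\begin{lemma}\label{l:count}
For every connected, locally finite, quasi-transitive graph of superlinear growth there is $\theta\in(0,1)$ such that, for every vertex $v$ and every finite set $B$,
\[
\sum_{\substack{D\ni v\\ D\text{ connected and full}}}\theta^{|\partial D|}\leq1
\qquad\text{and}\qquad
\sum_{D\in\cD(B)}\theta^{|\partial D|}\leq2^{|B|}.
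\]
\end{lemma}
\begin{proof}
By a theorem of Duminil-Copin, Goswami, Raoufi, Severo and Yadin \cite{DGRSY}, Bernoulli bond percolation on such a graph has $p_c<1$. By quasi-transitivity, $\inf_v\mathbb P_p(v\leftrightarrow\infty)>0$ for some $p<1$. Easo, Severo and Tassion \cite{EST} proved that, in every graph with the latter property, there is $\kappa\geq1$ such that each vertex is separated from infinity by at most $\kappa^n$ minimal edge cutsets of size $n$. The boundary of a connected full set $D\ni v$ is such a cutset and determines $D$. Hence the first inequality holds with $\theta\coloneqq1/(2\kappa)$.

The components of a full set $D$ are full, and their boundaries partition $\partial D$. Assigning each component of $D\in\cD(B)$ to one of its vertices in $B$, we bound the second sum by $(1+1)^{|B|}$.
\end{proof}

Finally, we recall the $2k$ functions theorem \cite{RS,AK}, which extends the four functions theorem of Ahlswede and Daykin \cite{AD}. Given a finite set $\Lambda$ and $\sigma^1,\dots,\sigma^k\in\{-1,1\}^\Lambda$, define the \emph{sorted configurations} $\sigma^{(1)}\geq\dots\geq\sigma^{(k)}$ by letting $\sigma^{(i)}_v$ be the $i$-th largest among $\sigma^1_v,\dots,\sigma^k_v$.

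\begin{thm}[Rinott--Saks, Aharoni--Keich]\label{th:2k}
Let $\alpha_i,\gamma_i\colon\{-1,1\}^\Lambda\to[0,\infty)$, for $i=1,\dots,k$, satisfy $\prod_i\alpha_i(\sigma^i)\leq\prod_i\gamma_i(\sigma^{(i)})$ for all $\sigma^1,\dots,\sigma^k$. Then
\[
\prod_{i=1}^k\sum_\sigma\alpha_i(\sigma)\leq\prod_{i=1}^k\sum_\sigma\gamma_i(\sigma).
\]
\end{thm}

\section{Interfaces in slabs}\label{sec:slabs}
In this section we construct a state $\mu_H$ with an interface confined to a slab of width $2H$. We show that the interface can be forced into any periodic position at a controlled cost (Corollary~\ref{cor:lower}) and that the magnetization changes sign far from the walls (Lemma~\ref{l:sign}).

Here and in Section~\ref{sec:proof} we work under the assumptions of Theorem~\ref{th:rigid}. We set $N\coloneqq\ker\varphi$, fix $v_0\in C_0$, and normalize $\psi(v_0)=0$. Each set $\{a<\psi\leq a+1\}$ consists of $q$ orbits of $N$. Since $\Gamma$ permutes the sheets, the stabilizer of a sheet is a subgroup of $N$ that acts on it with at most $q$ orbits. We can therefore fix $\theta$ such that Lemma~\ref{l:count} holds both for $G$ and for $C_0$. We also fix an integer $r\geq\max|d\psi|$ and a flow $f$ that calibrates $\psi$, and we define
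\[
c\coloneqq J+f\geq0.
\]
We call $e$ \emph{horizontal} if $d\psi(e)=0$. Then $c(e)=0$ if $d\psi(e)<0$, while $c$ has a positive minimum $c_0$ on the horizontal edges.

A \emph{half-space at level} $j\in\Z$ is an $N$-invariant set $A$ with $\{\psi>j\}\subseteq A\subseteq\{\psi\geq j\}$. We set $\tau\coloneqq J(\partial\{\psi>0\}/N)$.

\begin{lemma}\label{l:flux}
Every half-space $A$ satisfies $f(\partial A/N)=-\tau$ and $J(\partial A/N)=\tau+c(\partial A/N)$. Moreover, for every $j$, all the components of $\{\psi\leq j\}$ are infinite.
\end{lemma}
\begin{proof}
We have $f(\partial A/N)=-\frac12\sum_{E/N}f\,d\one_A$. By \eqref{eq:parts}, applied to the difference of two indicator functions, this number does not depend on $A$. It equals $-\tau$ for $A=\{\psi>0\}$, and both identities follow. Every edge leaving a component of $\{\psi\leq j\}$ has $d\psi>0$, hence $f>0$. Since $\dive f=0$, the component cannot be finite.
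\end{proof}

For an even integer $H>2r$, let
\[
S\coloneqq\{-H<\psi\leq H\},\qquad U^+\coloneqq\{\psi>H\},\qquad U^-\coloneqq\{\psi\leq-H\}.
\]
The group $N$ is amenable. We apply Remark~\ref{rmk:folner} to its action on $S$ and denote by $\Lambda\subseteq S$ the set corresponding to $F\subseteq N$. There are $o(|F|)$ edges between $\Lambda$ and $S\setminus\Lambda$, which we call \emph{lateral}. Let $E_\Lambda$ be the set of the non-lateral edges with at least one endpoint in $\Lambda$.

Consider the weight \eqref{eq:weight} with the sums restricted to $e\in E_\Lambda$ and $v\in\Lambda$. We denote by $Z(b)$ its sum over $\sigma\in\{-1,1\}^\Lambda$, with the spins equal to $\pm1$ on $U^\pm$, and by $Z(b;\mathcal E)$ the same sum restricted to an event $\mathcal E$. We write $Z^+(b)$ for the sum with the spins equal to $1$ on $U^+\cup U^-$. For a half-space $A$, let $Y_A$ be the set of the edges of $\partial A$ with both endpoints in $\Lambda$, and let $b^A$ be the field equal to $|b|$ on $A$ and to $-|b|$ elsewhere.

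\begin{prop}\label{prop:free}
There are $\beta_1,M>0$ such that the following facts hold for all $\beta\geq\beta_1$, all $H$ and all fields $b$.
\begin{itemize}
\item[(i)] $Z(b)\leq\exp\big((-2\beta\tau+M)|F|+o(|F|)\big)\,Z^+(|b|)$.
\item[(ii)] If $A$ is a half-space at level $j$, with $|j|<H-r$, then
\[
Z(b^A;[Y_A])\geq\exp\big(-(2\beta\tau+2\beta c(\partial A/N)+M)|F|\big)\,Z^+(|b|).
\]
\end{itemize}
\end{prop}
\begin{proof}
(i) We use the Fortuin--Kasteleyn expansion \cite{FK}. Declare the unoriented edges of $E_\Lambda$ closed with probability $e^{-2\beta J(e)}$ and open otherwise, independently. Let $Q_0$ be the set of the vertices of $\Lambda$ joined to $U^+\cup U^-$ by open paths, and set
\[
\Xi\coloneqq e^{|b|(Q_0)}\prod_Q2\cosh\big(|b|(Q)\big),
\]
where $Q$ runs over the open components of $\Lambda\setminus Q_0$. Then
\[
Z^+(|b|)=\mathbb E[\Xi]\qquad\text{and}\qquad Z(b)\leq\mathbb E[\Xi;\,U^+\nleftrightarrow U^-].
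\]
For $a,a'\geq0$ we have $\cosh a\cosh a'\leq\cosh(a+a')$ and $\cosh a\leq e^a$. Hence closing an edge multiplies $\Xi$ by at most $2$. Consequently, for every set $\Pi$ of distinct unoriented edges,
\begin{equation}\label{eq:closed}
\mathbb E[\Xi;\,\Pi\text{ is closed}]\leq2^{|\Pi|}e^{-2\beta J(\Pi)}\,\mathbb E[\Xi].
\end{equation}

Let $B$ be the set of the vertices of $U^+$ adjacent to $\Lambda$, so that $|B|\leq\Delta qr|F|$. Assume that $U^+\nleftrightarrow U^-$. Let $R\subseteq B\cup\Lambda$ be the union of the open components of the vertices of $B$, and let $D\in\cD(B)$ be the filling of $R$ in $G$. By Lemma~\ref{l:flux}, $D\cap U^-=\emptyset$. All the edges of $\Pi_D\coloneqq\partial D\cap E_\Lambda$ are closed. The other edges of $\partial D$ are lateral or have their tail in $B$, so that
\begin{equation}\label{eq:size}
|\partial D|\leq|\Pi_D|+\Delta|B|+o(|F|).
\end{equation}

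The flow out of $\Lambda\cap D$ is zero. Therefore, up to $o(|F|)$, the edges of $\Pi_D$ with tail in $\Lambda$ carry the opposite of the flow from $\Lambda\cap D$ to $U^+$. The remaining edges of $\Pi_D$ are the reverses of the edges from $\Lambda\setminus D$ to $U^+$. By Lemma~\ref{l:flux}, the total flow from $\Lambda$ to $U^+$ is $\tau|F|$. Thus
\begin{equation}\label{eq:cut}
J(\Pi_D)\geq-f(\Pi_D)\geq\tau|F|-o(|F|).
\end{equation}
The errors in \eqref{eq:size} and \eqref{eq:cut} come from the lateral edges, and are uniform in $D$.

Choose $\beta_1$ with $2e^{-2\beta_1\min J}\leq\theta$. We sum \eqref{eq:closed} over the sets $D\in\cD(B)$ that satisfy \eqref{eq:size} and \eqref{eq:cut}. By Lemma~\ref{l:count},
\[
\frac{Z(b)}{Z^+(|b|)}\leq e^{-2(\beta-\beta_1)\tau|F|+o(|F|)}\sum_D\theta^{|\Pi_D|}
\leq e^{-2(\beta-\beta_1)\tau|F|+o(|F|)}\big(2\theta^{-\Delta}\big)^{|B|}.
\]
This gives (i) for any $M\geq2\beta_1\tau+\Delta qr\log(2\theta^{-\Delta})$.

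(ii) The endpoints of the edges of $\partial A$ lie in $\{|\psi-j|\leq r\}\subseteq S$. Hence $\partial A\cap E_\Lambda=Y_A$, and the edges of $Y_A$ have at most $q(2r+1)|F|$ endpoints. By the FKG and Griffiths inequalities, the configurations that equal $1$ at all these endpoints contribute at least $2^{-q(2r+1)|F|}Z^+(|b|)$ to $Z^+(|b|)$. Flip all the spins outside $A$, including those of $U^-$. This maps such configurations injectively to configurations counted in $Z(b^A;[Y_A])$, and multiplies their weight by $e^{-2\beta J(Y_A)}$. Since $J(Y_A)\leq|F|\,J(\partial A/N)$, Lemma~\ref{l:flux} gives (ii) for any $M\geq q(2r+1)\log2$.
\end{proof}

To keep the interface away from the walls we add a weak field. Set $L\coloneqq8M+4$ and $\varepsilon\coloneqq L/H$, and define
\[
h(gv_0)\coloneqq\varepsilon s(g)\quad\text{for }g\in\Gamma,\qquad h\coloneqq0\quad\text{outside }\Gamma v_0.
\]
Let $\mu_H$ be the maximal Gibbs state on $S$ with field $h$ and with the spins frozen to $\pm1$ on $U^\pm$. It is $N$-invariant and tail trivial. Conditioning on the spins outside $\Lambda$ and removing the lateral edges, we get
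\begin{equation}\label{eq:compare}
\mu_H(\mathcal E)=e^{o(|F|)}\,Z(h;\mathcal E)/Z(h),
\end{equation}
uniformly over the events $\mathcal E$ that depend only on the spins in $\Lambda$.

\begin{corollary}\label{cor:lower}
Let $\beta\geq\beta_1$ and $M'\coloneqq2M+4L$. If $A$ is a half-space at level $j$, with $|j|<H-r$, then
\[
\mu_H([Y_A])\geq\exp\big(-(2\beta c(\partial A/N)+M')|F|-o(|F|)\big).
\]
\end{corollary}
\begin{proof}
The set $\Lambda\cap\Gamma v_0$ has $2H|F|$ elements, so that $\sum_\Lambda|h-h^A|\leq4L|F|$. Hence $Z(h;[Y_A])\geq e^{-4L|F|}Z(h^A;[Y_A])$, and we conclude by \eqref{eq:compare} and Proposition~\ref{prop:free}.
\end{proof}

For $j\in\Z$ we set $m_H(j)\coloneqq\mu_H(\sigma_{gv_0})$, where $\varphi(g)=j$. By $N$-invariance, this expectation does not depend on the choice of $g$. We fix $t\in\Gamma$ with $\varphi(t)=1$.

\begin{lemma}\label{l:sign}
The function $m_H$ is non-decreasing. There is $\beta_2\geq\beta_1$ such that $m_H(-H/2)<0<m_H(H/2)$ for all $\beta\geq\beta_2$ and all $H$.
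\end{lemma}
\begin{proof}
Regard the frozen spins as being subject to fields $\pm\infty$. Then the field at $tv$ is at least the field at $v$, for every $v\in V$. The first claim follows from the monotonicity of the maximal state.

By Lemma~\ref{l:count} and the classical Peierls argument, there is $\beta_2\geq\beta_1$ such that, for $\beta\geq\beta_2$, the zero-field plus state on $G$ has magnetization at least $1/2$ at every vertex. Suppose that $m_H(H/2)\leq0$. Define
\[
V_1\coloneqq\{gv_0:0<\varphi(g)\leq H/2\},\qquad X\coloneqq\sum_{v\in V_1\cap\Lambda}\sigma_v,\qquad h'\coloneqq h\one_{V\setminus V_1}.
\]
Then $\mu_H(X)\leq0$. We use Jensen's inequality, \eqref{eq:compare}, part (i) of Proposition~\ref{prop:free} for $h'$, and part (ii) for $h$ and $A=\{\psi>0\}$. They give
\[
1\leq\mu_H(e^{-\varepsilon X})=e^{o(|F|)}\frac{Z(h')}{Z(h)}\leq e^{2M|F|+o(|F|)}\frac{Z^+(|h'|)}{Z^+(|h|)}.
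\]
Let $\langle\cdot\rangle$ be the Ising measure on $\Lambda$ with field $|h'|$ and plus boundary condition on all of $V\setminus\Lambda$. It dominates the zero-field plus state, and $X$ has $H|F|/2$ terms. Therefore
\[
\frac{Z^+(|h|)}{Z^+(|h'|)}=e^{o(|F|)}\langle e^{\varepsilon X}\rangle\geq e^{\varepsilon\langle X\rangle-o(|F|)}\geq e^{L|F|/4-o(|F|)}.
\]
It follows that $L\leq8M$, a contradiction. The inequality $m_H(-H/2)<0$ is proved in the same way, with $V_1\coloneqq\{gv_0:-H/2<\varphi(g)\leq0\}$ and with $\mu_H(e^{\varepsilon X})$ in place of $\mu_H(e^{-\varepsilon X})$.
\end{proof}

\section{Proof of Theorem~\ref{th:rigid}}\label{sec:proof}
We now show that, under $\mu_H$, every translate of $C_0$ away from the walls is strongly magnetized. Together with Lemma~\ref{l:sign}, this forces the magnetization to jump between two consecutive levels. We start with the inequality obtained by sorting.

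\begin{lemma}\label{l:sorting}
Let $Y_1,\dots,Y_k$ be finite sets of edges with endpoints in $S$, and let $p(e)\coloneqq|\{i:e\in Y_i\}|$. Then
\[
\prod_{i=1}^k\mu_H([Y_i])\leq\exp\Big(-2\beta\sum_{e\in E}J(e)\min\{p(e),p(\bar e)\}\Big).
\]
\end{lemma}
\begin{proof}
Denote the right-hand side by $\zeta$. Since $\mu_H$ is a limit of finite-volume Ising measures, and boundary conditions act as fields, it is enough to consider an Ising measure with an arbitrary field on a finite set that contains all the endpoints. Let $\omega$ be its weight, and let $\sigma^i\in[Y_i]$ for $i=1,\dots,k$.

Sorting preserves $\sum_i\sigma^i_v$ for each $v$, and hence the total contribution of the field. Fix an edge $e$. Suppose that $a$ of the configurations belong to $[\{e\}]$ and $a'$ of them belong to $[\{\bar e\}]$. Then $a\geq p(e)$ and $a'\geq p(\bar e)$. The endpoints of $e$ disagree in $a+a'$ of the original configurations and in $|a-a'|$ of the sorted ones. So the total energy of the unoriented edge decreases by $4J(e)\min\{a,a'\}$. This shows that $\prod_i\omega(\sigma^i)\leq\zeta\prod_i\omega(\sigma^{(i)})$. We conclude by Theorem~\ref{th:2k}, with $\alpha_i=\omega\one_{[Y_i]}$ and $\gamma_i=\zeta^{1/k}\omega$.
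\end{proof}

\begin{prop}\label{prop:peierls}
Let $\beta\geq\beta_1$, and let $C$ be a translate of $C_0$ on which $\psi=j$, with $|j|<H-r$. If $D\subseteq C$ is finite or has finite complement in $C$, then
\[
\mu_H([\partial_CD])\leq\exp\big(-(2\beta c_0-qM')|\partial_CD|\big).
\]
\end{prop}
\begin{proof}
Let $E_C$ be the set of the horizontal edges with endpoints in $NC$. It consists of finitely many $N$-orbits. Define the finitely supported function $\chi\colon V\to\Z$ by $\chi\coloneqq\one_D$ if $D$ is finite, and by $\chi\coloneqq-\one_{C\setminus D}$ otherwise. For $v\in NC$ and $e\in E_C$ set
\[
x(v)\coloneqq\sum_{g\in N}\chi(gv),\qquad\ell(e)\coloneqq|\{g\in N:ge\in\partial_CD\}|.
\]
Both functions are $N$-invariant. A horizontal edge has both endpoints in $C$ or none, so that
\begin{equation}\label{eq:imbalance}
\ell(e)-\ell(\bar e)=x(e^-)-x(e^+)\quad\text{for every }e\in E_C.
\end{equation}
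In particular $|dx|\leq|\partial_CD|$ on $E_C$. The quotient of the graph $(NC,E_C)$ by $N$ is connected and has at most $q$ vertices. Hence the set $I\coloneqq\{i\in\Z:\min x\leq i<\max x\}$ satisfies
\begin{equation}\label{eq:few}
|I|\leq q|\partial_CD|.
\end{equation}

We compensate for the imbalance \eqref{eq:imbalance} by means of the half-spaces
\[
A_i\coloneqq\{\psi>j\}\cup\{v\in NC:x(v)\leq i\},\qquad i\in I.
\]
An edge $e\in E_C$ belongs to $\partial A_i$ for exactly $\max\{dx(e),0\}$ indices $i$. By \eqref{eq:imbalance}, the function
\[
n(e)\coloneqq\ell(e)+|\{i\in I:e\in\partial A_i\}|
\]
satisfies $n(e)=n(\bar e)$ on $E_C$. Since $f$ is antisymmetric, we get
\begin{equation}\label{eq:cost}
\sum_{e\in E_C/N}J(e)n(e)=\sum_{e\in E_C/N}c(e)n(e)=c(\partial_CD)+\sum_{i\in I}c(\partial A_i/N).
\end{equation}
In the last step we used that the edges of $\partial A_i\setminus E_C$ have $d\psi<0$, and hence $c=0$.

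We apply Lemma~\ref{l:sorting} to the family formed by the sets $g\,\partial_CD$, for $g\in F$, and by the sets $Y_{A_i}$, for $i\in I$. Fix $e\in E_C$ and let $a\in F$. The edge $ae$ belongs to $g\,\partial_CD$ if and only if $g=ak^{-1}$ for one of the $\ell(e)$ elements $k\in N$ with $ke\in\partial_CD$. For all but $o(|F|)$ choices of $a$, all these elements $g$ lie in $F$, and both endpoints of $ae$ lie in $\Lambda$. The same applies to $\bar e$. Therefore $p(ae)=p(a\bar e)=n(e)$ for all but $o(|F|)$ elements $a\in F$. By the $N$-invariance of $\mu_H$, we obtain
\[
\mu_H([\partial_CD])^{|F|}\prod_{i\in I}\mu_H([Y_{A_i}])\leq\exp\Big(-2\beta|F|\sum_{e\in E_C/N}J(e)n(e)+o(|F|)\Big).
\]
We insert \eqref{eq:cost} on the right and Corollary~\ref{cor:lower} on the left. The terms $c(\partial A_i/N)$ cancel. Taking the $|F|$-th root and passing to the limit, we find
\[
\mu_H([\partial_CD])\leq\exp\big(-2\beta c(\partial_CD)+M'|I|\big).
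\]
The statement follows from \eqref{eq:few} and from $c(\partial_CD)\geq c_0|\partial_CD|$.
\end{proof}

Set $\delta\coloneqq e^{-c_0\beta}$. We choose $\beta_0\geq\beta_2$ so that $\delta\leq1/4$ and $e^{qM'}\delta\leq\theta$ for $\beta\geq\beta_0$. This choice does not depend on $H$. For such $\beta$, Proposition~\ref{prop:peierls} gives
\begin{equation}\label{eq:peierls}
\mu_H([\partial_CD])\leq(\delta\theta)^{|\partial_CD|}.
\end{equation}
This estimate concerns finite contours only. The next lemma rules out the infinite ones.

\begin{lemma}\label{l:coexistence}
Let $\beta\geq\beta_0$ and let $C$ be as in Proposition~\ref{prop:peierls}. Then, $\mu_H$-almost surely, $C$ does not have infinite clusters of both signs.
\end{lemma}
\begin{proof}
Let $C^\infty$ be the union of the infinite plus clusters of $C$. We call an edge $e$ of $C$ \emph{exposed} if $e^-\in C^\infty$ and $e^+$ lies in an infinite component of $C\setminus C^\infty$. An infinite minus cluster is contained in such a component, and this component is adjacent to $C^\infty$ unless $C^\infty$ is empty. So it is enough to show that a given edge $e$ is exposed with probability zero.

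We apply Remark~\ref{rmk:folner} to the action on $C$ of its stabilizer $K\subseteq N$, with $e^-$ among the representatives. Let $\Sigma\subseteq C$ be the set corresponding to $F\subseteq K$, and let $B$ be the set of the tails of the edges of $\partial_C\Sigma$. Then $|B|\leq|\partial_C\Sigma|=o(|F|)$. Let $X$ be the number of exposed edges with tail in $\Sigma$. By invariance, $\mu_H(X)\geq|F|\,\mu_H(e\text{ is exposed})$.

Let $D$ be the filling of $C^\infty\cap\Sigma$ in the graph $C$. Every component of $C^\infty\cap\Sigma$ meets $B$, so that $D\in\cD(B)$. Every exposed edge with tail in $\Sigma$ belongs to $\partial_CD$, so that $X\leq|\partial_CD|$. Moreover, the event $[\partial_CD\setminus\partial_C\Sigma]$ occurs.

For a deterministic $D$, this event is mapped into $[\partial_CD]$ by resetting the spins at the endpoints of the edges of $\partial_C\Sigma$ to $1$ inside $D$ and to $-1$ outside $D$. Each spin in $S$ takes both values with conditional probability bounded away from zero. Hence
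\[
\mu_H([\partial_CD\setminus\partial_C\Sigma])\leq e^{o(|F|)}\mu_H([\partial_CD]),
\]
uniformly in $D$. By \eqref{eq:peierls} and Lemma~\ref{l:count},
\[
\mu_H(2^X)\leq e^{o(|F|)}\sum_{D\in\cD(B)}(2\delta\theta)^{|\partial_CD|}\leq e^{o(|F|)}2^{|B|}=e^{o(|F|)}.
\]
Jensen's inequality gives $\mu_H(X)=o(|F|)$, and so $e$ is exposed with probability zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rigid}]
Fix $\beta\geq\beta_0$, and let $C$ be a translate of $C_0$ at a level $j$ with $|j|<H-r$. The existence of an infinite cluster of a given sign in $C$ is a tail event. By Lemma~\ref{l:coexistence}, there is a deterministic sign $\eta$ such that, $\mu_H$-almost surely, all the clusters of $C$ of sign $-\eta$ are finite.

If $v\in C$ and $\sigma_v=-\eta$, then the filling in $C$ of the cluster of $v$ is a connected full set $D\ni v$. The event $[\partial_CD]$ occurs if $\eta=-1$, and the event $[\partial_C(C\setminus D)]$ occurs if $\eta=1$. By \eqref{eq:peierls} and Lemma~\ref{l:count},
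\begin{equation}\label{eq:one}
\mu_H(\sigma_v=-\eta)\leq\delta
\end{equation}
and, for every $k$,
\begin{equation}\label{eq:tight}
\mu_H(v\text{ lies in a cluster of sign }-\eta\text{ with at least }k\text{ vertices})
\leq\sum_{\substack{D\ni v,\ |D|\geq k\\ D\text{ connected and full}}}\theta^{|\partial_CD|}.
\end{equation}
The right-hand side of \eqref{eq:tight} tends to zero as $k\to\infty$. It does not depend on $H$, and it is unchanged if $v$ and $C$ are translated together.

By \eqref{eq:one}, $m_H(j)$ is non-zero and has sign $\eta$. Lemma~\ref{l:sign} then provides an integer $j_H\in[-H/2,H/2]$ such that, for all the sheets under consideration, $\eta=1$ if and only if $j>j_H$. Let $\tilde\mu_H$ be the law of $(\sigma_{t^{j_H}v})_{v\in V}$ under $\mu_H$, and let $\mu$ be a subsequential weak limit of $\tilde\mu_H$ as $H\to\infty$. Since $N$ is normal, these measures are $N$-invariant. Under $\tilde\mu_H$ no spin in $\{|\psi|<H/2\}$ is frozen, and the field is at most $L/H$ in absolute value. Hence $\mu$ is a zero-field Gibbs state on $G$.

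Fix $g\in\Gamma$. For large $H$, the estimates above apply to the sheet $t^{j_H}gC_0$, with $\eta=s(g)$. The events in \eqref{eq:peierls}, \eqref{eq:one} and \eqref{eq:tight} depend on finitely many spins. So the three estimates hold for $\mu$, with $C=gC_0$ and $\eta=s(g)$. This proves (i), and it shows that $\mu$-almost surely $C$ has no infinite cluster of sign $-s(g)$.

Finally, suppose that all the clusters of $C$ are finite. Let $D_0$ be the cluster of a fixed vertex $v$, and let $D_{k+1}$ be the union of $D_k$ and of the clusters adjacent to it. By induction, the tails of the edges of $\partial_CD_k$ all have one sign, and their heads have the opposite sign. The fillings of the sets $D_k$ thus give infinitely many connected full sets $D\ni v$ for which $[\partial_CD]$ or $[\partial_C(C\setminus D)]$ occurs. By \eqref{eq:peierls}, Lemma~\ref{l:count} and the Borel--Cantelli lemma, this has $\mu$-probability zero. This proves (ii).
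\end{proof}

\begin{corollary}\label{cor:extremal}
Under the assumptions of Theorem~\ref{th:rigid}, for every $\beta\geq\beta_0$ there are infinitely many extremal Gibbs states that are not periodic.
\end{corollary}
\begin{proof}
Let $\Omega$ be the event that the property in (ii) holds for all $g\in\Gamma$. Since $\mu(\Omega)=1$, some extremal Gibbs state $\mu'$ satisfies $\mu'(\Omega)=1$. The events $t^k\Omega$, $k\in\Z$, are pairwise disjoint, so the extremal states $t^k\mu'$ are distinct. None of them is periodic, because every finite-index subgroup of $\Gamma$ contains a non-zero power of $t$.
\end{proof}

\section{Calibrated height functions}\label{sec:heights}
In this section we prove Theorem~\ref{th:direction}. We use the description of the zero-temperature Wulff shape by periodic flows, which is a form of the duality between flows and cuts; compare \cite{CK}. Amenability plays no role here.

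Let $\pi\colon\Gamma\to\Z^3$ be a surjective homomorphism. Since the action is free, there is a map $\xi\colon V\to\R^3$ with $\xi(gv)=\xi(v)+\pi(g)$. We endow the finite-dimensional space of the $\Gamma$-invariant antisymmetric functions on $E$ with the scalar product $\sum_{E/\Gamma}ff'$, and we denote by $\cF$ the subspace of flows. By \eqref{eq:parts},
\begin{equation}\label{eq:perp}
\cF^\perp=\{du:u\colon V\to\R\text{ is $\Gamma$-invariant}\}.
\end{equation}
Define the linear map $T\colon\cF\to\R^3$ and the polytopes $P$ and $W$ by
\[
Tf\coloneqq\sum_{e\in E/\Gamma}f(e)\,d\xi(e),\qquad P\coloneqq\{f\in\cF:f\leq J\},\qquad W\coloneqq T(P).
\]
By antisymmetry, the condition $f\leq J$ is equivalent to $|f|\leq J$. We call $W$ the \emph{Wulff polytope}. For $w\in W$, let $f_w$ be the element of least norm in $P\cap T^{-1}(w)$.

\begin{lemma}\label{l:selection}
The polytope $W$ is symmetric and contains $0$ in its interior. The map $w\mapsto f_w$ is odd and continuous.
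\end{lemma}
\begin{proof}
If $\nu\in\R^3$ is orthogonal to $T(\cF)$, then $\nu\cdot d\xi=du$ for an invariant $u$, by \eqref{eq:perp}. As $G$ is connected, $\nu\cdot\xi$ is invariant, and so $\nu=0$. Thus $T$ is surjective. Since $P$ is a symmetric neighborhood of $0$ in $\cF$, the first claim follows, and $f_{-w}=-f_w$.

Let $w_k\to w$ and suppose that $f_{w_k}\to f'$. Then $f'\in P\cap T^{-1}(w)$. For large $k$, the flow $f_{w_k}+\frac12(f_w-f')$ belongs to $P\cap T^{-1}(w_k)$. Indeed, if $f'(e)=J(e)$ the added term is non-positive at $e$, while if $f'(e)<J(e)$ the constraint at $e$ is strict in the limit. It follows that $\|f_w\|\leq\|f'\|\leq\|\frac12(f'+f_w)\|$, which forces $f'=f_w$. Since $P$ is compact, this proves continuity.
\end{proof}

We say that $e$ is \emph{slack} for $w$ if $|f_w(e)|<J(e)$. Fix $v_0\in V$. Let $C_w$ be the component of $v_0$ in the $\Gamma$-invariant subgraph formed by the slack edges, and let $K_w$ be its stabilizer in $\Gamma$.

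\begin{prop}\label{prop:borsuk}
There is a point $w$ in the boundary $\partial W$ such that $\pi(K_w)$ has rank at least two.
\end{prop}
\begin{proof}
Assume that $\pi(K_w)$ has rank at most one for every $w\in\partial W$. For $v\in V$ define
\[
a_w(v)\coloneqq\max_\gamma\prod_{e\in\gamma}\Big(1-\frac{|f_w(e)|}{J(e)}\Big),
\]
where $\gamma$ runs over the paths, possibly of length zero, from a point of $\Gamma v_0$ to $v$. If a path visits an orbit twice, we can delete the part in between and translate the initial part. So it suffices to consider paths with fewer than $q$ edges. The function $a_w$ is $\Gamma$-invariant, is positive exactly on $\Gamma C_w$, and is even and continuous in $w$. Hence
\[
\Phi\colon\partial W\to\R^{E/\Gamma},\qquad\Phi(w)(e)\coloneqq a_w(e^-)f_w(e),
\]
is odd and continuous. Our assumption implies $C_w\neq V$. An edge leaving $C_w$ is not slack, and so $\Phi(w)\neq0$ for all $w\in\partial W$.

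We claim that the image of $\Phi$ is a finite union of Lipschitz images of bounded subsets of $\R$. Partition $\partial W$ into finitely many classes according to the set $\{e:f_w(e)=J(e)\}$, and fix a class. On it the slack edges, the component $C=C_w$ and the group $K=K_w$ do not vary. Let $E_0$ be the set of the slack edges with endpoints in $\Gamma C$, and let $\cF_0$ be the space of the flows that vanish outside $E_0$.

If $\nu\in\R^3$ is orthogonal to $\pi(K)$, then the formula $u(gv)\coloneqq\nu\cdot\xi(v)$, for $g\in\Gamma$ and $v\in C$, defines an invariant function on $\Gamma C$, which we extend by zero. It satisfies $du=\nu\cdot d\xi$ on $E_0$. By \eqref{eq:perp}, $\nu$ is orthogonal to $T(\cF_0)$. Therefore $\dim T(\cF_0)\leq1$.

Let $w,w'$ belong to the class. The flows $f_w$ and $f_{w'}$ agree on the non-slack edges, so that $(f_w-f_{w'})\one_{E_0}\in\cF_0$. Adding to $f_w$ a small element of $\cF_0\cap\ker T$ keeps it in $P\cap T^{-1}(w)$. By minimality, $f_w$ is orthogonal to $\cF_0\cap\ker T$, and so is $f_{w'}$. Hence $(f_w-f_{w'})\one_{E_0}$ lies in the orthogonal complement of $\cF_0\cap\ker T$ in $\cF_0$, which has dimension at most one. Thus, as $w$ varies in the class, $f_w\one_{E_0}$ stays in a bounded subset of an affine line. On the class, $\Phi(w)$ is a Lipschitz function of $f_w\one_{E_0}$, because paths of non-zero weight use only edges of $E_0$, and $f_w$ is fixed on the other edges with tail in $\Gamma C$. The claim follows.

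For every small $\rho>0$, the compact set $\Phi(\partial W)$ can therefore be covered by $O(1/\rho)$ balls of radius $\rho$ centered in it. Choose a linear map $\Theta\colon\R^{E/\Gamma}\to\R^2$ uniformly at random among those of operator norm at most one. Since $\Phi(\partial W)$ is at positive distance from the origin, for each center $y$ the event $|\Theta y|\leq\rho$ has probability $O(\rho^2)$, uniformly in $y$. So $\Theta\circ\Phi$ has a zero with probability $O(\rho)$. We obtain a continuous odd map from $\partial W$ to $\R^2\setminus\{0\}$. Radial projection is an odd homeomorphism between $\partial W$ and the two-dimensional sphere, and this contradicts the Borsuk--Ulam theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:direction}]
Let $w$ be given by Proposition~\ref{prop:borsuk}, and let $\nu\neq0$ be an outer normal to $W$ at $w$. Then $f_w$ maximizes $f\mapsto\nu\cdot Tf$ on $P$. By the theorem of Goldman and Tucker \cite{GT}, every solvable linear program has a strictly complementary pair of primal and dual solutions. In view of \eqref{eq:perp}, there are then a maximizer $f\in P$ and invariant functions $\lambda\colon E\to[0,\infty)$ and $u\colon V\to\R$ such that, for every $e\in E$,
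\[
\nu\cdot d\xi(e)=\lambda(e)-\lambda(\bar e)+du(e),\qquad\text{and}\qquad\lambda(e)>0\iff f(e)=J(e).
\]
Set $\psi\coloneqq\nu\cdot\xi-u$. The numbers $\lambda(e)$ and $\lambda(\bar e)$ cannot both be positive. Hence $d\psi(e)>0$ if and only if $f(e)=J(e)$.

Complementary slackness holds also for the maximizer $f_w$. So $\lambda$ vanishes on the edges that are slack for $w$, and $\psi$ is constant on $C_w$. Since $\psi(gv)=\psi(v)+\nu\cdot\pi(g)$, the vector $\nu$ is orthogonal to $\pi(K_w)$, which contains two independent integer vectors. After multiplying $\nu$ and $\psi$ by a positive constant, we may thus assume that $\nu$ is a primitive integer vector. Then $\psi$ is a calibrated height function, and $C_w$ is contained in one of its sheets.

Choose $g_1,g_2\in K_w$ with independent images under $\pi$. The vertices $g_1^ag_2^bv_0$, for $a,b\in\Z$, are distinct and lie within distance $O(|a|+|b|)$ from $v_0$ in $C_w$. Therefore this sheet has at least quadratic growth.
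\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
A $\Gamma$-network is also a $\Gamma'$-network for every finite-index subgroup $\Gamma'$, with the same periodic states. We may therefore assume that $\Gamma$ surjects onto $\Z^3$. The result follows from Theorem~\ref{th:direction} and Corollary~\ref{cor:extremal}.
\end{proof}

\begin{rmk}
An arbitrary facet of $W$ would not serve in this proof. Consider the subgraph of $\Z^3$ that contains all the edges parallel to the third axis, those parallel to the first axis at even heights, and those parallel to the second axis at odd heights, with $J\equiv1$. Its Wulff polytope is a box. The sheets corresponding to the top facet are lines, although their directions span a plane. The sheets corresponding to the side facets are two-dimensional.
\end{rmk}

\section{Cayley graphs}\label{sec:cayley}
Let $\Gamma$ be an amenable group with a finite symmetric generating set $\cS$ that does not contain the identity. We consider the Cayley graph with edges $(g,ga)$, for $a\in\cS$, and couplings $J(g,ga)=J_a=J_{a^{-1}}>0$. Theorem~\ref{th:main} applies, for all choices of $\cS$ and $J$, to the integer unitriangular groups of size at least four and to the discrete Heisenberg groups of dimension at least five. It also applies to groups of exponential growth such as $\Z\wr\Z$, which contains $\Z^3\wr\Z$ with index three. On Cayley graphs, the assumption of Theorem~\ref{th:rigid} can also be checked algebraically.

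\begin{prop}\label{prop:cayley}
Let $\varphi\colon\Gamma\to\Z$ be a surjective homomorphism such that $\cS\cap\ker\varphi$ generates an infinite group that is not virtually cyclic. Then there is $c_0>0$ such that, for all large $\beta$, some Gibbs state $\mu$ satisfies
\[
\mu(\sigma_g=-1)\leq e^{-c_0\beta}\quad\text{if }\varphi(g)>0,\qquad
\mu(\sigma_g=1)\leq e^{-c_0\beta}\quad\text{if }\varphi(g)\leq0.
\]
Moreover, there are infinitely many extremal Gibbs states that are not periodic.
\end{prop}
\begin{proof}
The formula $f(g,ga)\coloneqq J_a\sgn\varphi(a)$ defines a flow, which calibrates the height function $\varphi$. The sheet through the identity is a Cayley graph of the group generated by $\cS\cap\ker\varphi$. It has superlinear growth, since groups of at most linear growth are virtually cyclic; see \cite{Man}. We apply Theorem~\ref{th:rigid} and Corollary~\ref{cor:extremal}.
\end{proof}

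\begin{corollary}\label{cor:nilpotent}
Let $\Gamma$ be a finitely generated nilpotent group of at least cubic growth. Assume that $\cS$ contains all the non-trivial products of at most two elements of some generating set $\cS_0$. Then, for all large $\beta$, there are infinitely many extremal Gibbs states that are not periodic.
\end{corollary}
\begin{proof}
We use two standard facts: the torsion elements of $\Gamma$ form a finite normal subgroup, and a subgroup whose image in the abelianization has finite index has itself finite index. By the second one, the abelianization has rank at least two. In view of Theorem~\ref{th:main}, we may assume that its rank is two.

Let $\pi\colon\Gamma\to\Z^2$ be surjective, and choose $x,y\in\cS_0$ with independent images. They generate a finite-index subgroup. The element $z\coloneqq xy(yx)^{-1}$ has infinite order, for otherwise $x$ and $y$ would commute modulo torsion and $\Gamma$ would have quadratic growth. Choose a surjective homomorphism $\varphi\colon\Gamma\to\Z$ with $\varphi(xy)=0$. Then $xy$ and $yx$ belong to $\cS\cap\ker\varphi$. The group that they generate contains the elements $xy$ and $z$ of infinite order, and these have no common non-trivial power because $\pi(z)=0\neq\pi(xy)$. So this group is not virtually cyclic, and Proposition~\ref{prop:cayley} applies.
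\end{proof}

\begin{rmk}\label{rmk:limits}
For the three-dimensional discrete Heisenberg group with its two standard generators, the sheets of every height function are lines or points. For the lamplighter group $(\Z/2\Z)\wr\Z$ they are finite. Our criterion gives no information on these graphs. We also stress that the states of Theorem~\ref{th:rigid} are limits of recentered states in slabs. We do not claim that they arise from the boundary condition $\sgn\psi$ on a prescribed sequence of boxes.
\end{rmk}

\end{document}
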